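\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{DS}{Theorem \cite[Theorem 0.1]{DSc}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\MSpin}{\mathrm{MSpin}}

\begin{document}
\title{On the Lusternik--Schnirelmann Category of Blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

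\begin{abstract}
For every $d\geq 3$ we construct a smooth complex projective variety of dimension $d$ whose Lusternik--Schnirelmann category drops from $2d-1$ to $d+1$ under a single blow-up with smooth center. As a result, Rudyak's inequality holds for all birational morphisms of smooth projective $d$--folds exactly when $d\leq 2$. This settles a problem of Dranishnikov and Kundu.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The \textit{Lusternik--Schnirelmann category} $\cat Z$ of a space $Z$ is the least $k$ for which $Z$ is a union of $k+1$ open sets, each contractible in $Z$. A birational morphism $X'\to X$ of smooth complex projective varieties preserves the fundamental group and is split injective on cohomology. One is led to ask, ``Is $\cat X'$ always at least $\cat X$?''

The inequality $\cat M\geq\cat N$ was proposed by Rudyak \cite{R1} for any degree one map $M\to N$ of closed oriented manifolds. He proved it in dimensions at most four \cite{R2}, and for stably parallelizable manifolds in a range of dimensions \cite{R1}. Dranishnikov and Scott extended the second result to maps that are \textit{normal}, ie, for which the stable normal bundle of $M$ is pulled back from $N$:

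\begin{DS}
Let $M\to N$ be a normal map of degree one between closed smooth manifolds, with $N$ an $(r-1)$--connected space, $r\geq 1$. If $\dim N\leq 2r\cat N-3$, then $\cat M\geq\cat N$.
\end{DS}

Blow-ups need not be normal maps. Dranishnikov and Kundu \cite[Section 1]{DK}, who proved the inequality for simply connected spin manifolds of dimension at most eight, single out birational morphisms of smooth projective varieties as perhaps the most interesting open case. They note that the blow-up of a point is covered by the connected sum formula of \cite{DSa}. The simply connected case is also clear, since then the category of each variety equals its complex dimension.

In this paper we answer the question in every dimension. Roughly, we build a variety with finite fundamental group which, modulo a large integer, is bordant to an abelian variety. Its category is large because of an obstruction that is a multiple of the stable Hopf map $\eta$. Blowing up the base locus of a pencil kills $\eta$, and nearly half of the category disappears with it.

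\subsection*{Main Results}
Varieties are complex and connected, and their dimensions are complex dimensions.

\begin{thmA}
For every $d\geq 3$ there are a smooth projective variety $X$ of dimension $d$ and a smooth subvariety of codimension two in $X$, with blow-up $X'\to X$, such that
\[
\cat X=2d-1\qquad\text{and}\qquad \cat X'=d+1.
\]
The canonical bundle of $X$ is ample, and $\pi_1(X)\cong(\Z/4)^{2d-1}$.
\end{thmA}

\noindent Our second result shows that these examples are close to extremal, and that every intermediate behavior occurs.

\begin{thmB}
\textup{(i)} If a birational morphism $X'\to X$ of smooth projective $d$--folds satisfies $\cat X'<\cat X$, then $d\geq 3$ and
\[
d\leq\cat X'<\cat X<2d.
\]
\textup{(ii)} For all integers $d<a<b<2d$ there is a blow-up $X'\to X$ of a smooth projective $d$--fold along a smooth center with $\cat X'=a$ and $\cat X=b$.
\end{thmB}

\begin{rmks}
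(1) Part (i) collects known facts. The two parts leave undecided only the pairs with $\cat X'=d$, and we do not know whether these occur.\\
(2) The variety $X$ of Theorem A is spin and satisfies the numerical hypothesis of the theorem of Dranishnikov and Scott with $r=1$. Its blow-up is not spin.\\
(3) Our proof of the upper bound on category resembles the method by which Peter produces section data for embedded thickenings \cite[Section 4]{P}. A section is first found for a comparison problem. It is then lifted back through a highly cartesian square, and Poincar\'e duality limits the degrees in which obstructions can lie. In our case the sections are those of Ganea fibrations. The connectivity of the relevant square is known from \cite{DKR}, and lifts to Ganea spaces are extended across bordisms in \cite{DSc} and \cite{DK}.\\
(4) Several other ideas come from earlier work. An obstruction of the form $\eta\cdot z$ to compressing a classifying map appears in work of Bolotov \cite{Bo} and, in connection with category, of Dranishnikov \cite{Dr}. Bolotov and Dranishnikov \cite{BD} showed that it vanishes when the universal cover is not spin. The threefolds of Section \ref{sec:blowup} are variants of the Godeaux--Serre varieties \cite{Se}. The link between rank two bundles on a threefold and spin structures on curves is due to Atiyah and Rees \cite{AR}. Highly divisible degrees are used to control normal bordism classes in the work of Traving and Kreck on complete intersections (see \cite{Kr}).
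\end{rmks}

\subsection*{Notation and Conventions}
Spaces have the homotopy type of CW complexes. A map is $r$--\textit{connected} if its homotopy fibers are $(r-1)$--connected. A commutative square is $r$--\textit{cartesian} if the map from its initial corner to the homotopy pullback is $r$--connected. We write $\Sp$ for the sphere spectrum, $\Sp/N$ for the mod $N$ Moore spectrum, $\PP^m$ for complex projective space, and $\tau_Y$ and $\omega_Y$ for the tangent and canonical bundles of $Y$. External sums and tensor products of bundles are denoted by $\boxplus$ and $\boxtimes$.

\subsection*{Ganea Fibrations}
The facts recalled here can be found in \cite{CLOT}. For a connected based space $Y$, the \textit{Ganea fibration} $G_k(Y)\to Y$ is the fiberwise join of $k+1$ copies of the path fibration. It is natural in $Y$, and it has a section if and only if $\cat Y\leq k$. If $\cat Z\leq k$, then every map $Z\to Y$ lifts to $G_k(Y)$. The fiber $F_k(Y)$ is the join of $k+1$ copies of $\Omega Y$. It is $(k-1)$--connected in general, and $2k$--connected when $Y$ is simply connected.

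We will use the inequality $\cat(Y\times Z)\leq\cat Y+\cat Z$, and the following form of the cup length bound. Let $x_i\colon\Sigma^\infty Z\to R_i$, $1\leq i\leq r$, be maps to arbitrary spectra, with $Z$ connected. If the product
\[
x_1\cdots x_r\colon\Sigma^\infty Z\longrightarrow R_1\wedge\cdots\wedge R_r
\]
is essential, then $\cat Z\geq r$. Indeed, the reduced diagonal $Z\to Z^{\wedge r}$ is null-homotopic when $\cat Z<r$.

\subsection*{Euler Classes}
For a stable vector bundle $\xi$ over $Y$, let $\Omega_n(Y;\xi)$ be the bordism group of closed smooth $n$--manifolds $Z$ with a map $j\colon Z\to Y$ and an isomorphism between the stable normal bundle of $Z$ and $j^*\xi$. It is $\pi_n$ of the Thom spectrum $Y^\xi$, where $\xi$ is given rank zero.

Let $F$ be a vector bundle over $Y$. Its zero section defines the \textit{Euler class} $e(F)\in\pi^0(Y^{-F})$. This group consists of the homotopy classes of stable sections of the fiberwise one-point compactification of $F$. Euler classes are natural, and $e(F\boxplus F')=e(F)\times e(F')$. When $Y$ is a closed manifold, Atiyah duality gives
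\[
\pi^0(Y^{-F})\cong\Omega_n(Y;F-\tau_Y),\qquad n=\dim_{\mathbb R}Y-\rank_{\mathbb R}F,
\]
and $e(F)$ corresponds to the zero locus of any section transverse to zero (see \cite{Ko}). A spin structure on $F-\tau_Y$ likewise identifies $\MSpin^0(Y^{-F})$ with $\Omega_n^{\Spin}(Y)$, and the Euler class with the zero locus in its induced spin structure.

\subsection*{Zero Loci}
We call a holomorphic vector bundle \textit{positive} if it is positive in the sense of Griffiths \cite{Gr}. Sums of ample line bundles are positive, and so is the tensor product of a globally generated bundle with an ample line bundle. We need the following form of the Lefschetz theorem, and we recall the proof from \cite{Gr}.

\begin{lem}\label{lem:lefschetz}
Let $F$ be a positive bundle on a smooth projective variety $Y$, and let $Z$ be the zero locus of a holomorphic section $s$ that is transverse to zero. Set $d=\dim Y-\rank F\geq 0$. Then $Z\to Y$ is $d$--connected.
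\end{lem}

\begin{proof}
At a point of $Y-Z$, the vectors $v$ with $\nabla_vs\in\C s$ form a complex subspace of dimension at least $d+1$. On this subspace the Levi form of $\log|s|^2$ equals $-\langle\Theta(v,\bar v)s,s\rangle/|s|^2$, where $\Theta$ is the curvature, so it is negative definite. Hence a close Morse approximation to $\log|s|^2$, taken outside a tubular neighborhood of $Z$, has only critical points of index at least $d+1$.
\end{proof}

We also use the Hartshorne--Serre construction in the following form \cite[Theorem 1.1]{Ar}. Let $E$ be a smooth subvariety of codimension two in a smooth variety $T$. Let $\mathcal L$ be a line bundle on $T$ which restricts to the determinant of the normal bundle of $E$, and assume that $H^2(T,\mathcal L^{-1})=0$. Then there is a rank two bundle with determinant $\mathcal L$ and a section whose scheme of zeros is $E$.

\subsection*{Outline}
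Section \ref{sec:blowup} constructs $X$ and $X'$. Section \ref{sec:twisting} proves the Twisting Theorem, which says that an Euler class changes little when its bundle is tensored with a highly divisible line bundle. Section \ref{sec:sections} produces sections of Ganea fibrations from divisibility in normal bordism. Theorems A and B are proved in Section \ref{sec:proofs}.

\section{The Blow-up Map}\label{sec:blowup}

Fix $d\geq 3$, and set
\[
r=2d-1,\qquad \pi=(\Z/4)^r,\qquad N=|\pi|^{2d+1}.
\]
We begin by placing an elliptic curve inside a threefold with finite fundamental group.

\begin{lem}\label{lem:threefold}
Let $E$ be an elliptic curve, and let $\rho\colon\pi_1(E)\to G$ be a surjection onto a nontrivial finite group. There are a smooth projective threefold $T\supset E$ and a rank two algebraic vector bundle $W$ on $T$ with the following properties.
\begin{itemize}
\item[(i)] We have $\pi_1(T)\cong G$, and the inclusion of $E$ induces $\rho$.
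\item[(ii)] If $G$ is cyclic, then $[E]\in H_2(T;\Z)$ is $N$ times a spherical class.
\item[(iii)] The curve $E$ is the zero locus of a section of $W$ transverse to zero, and $\det W\cong\omega_T^{-1}$.
\item[(iv)] The spin structure on $W-\tau_T$ given by the isomorphism in \textup{(iii)} induces on $E$ the spin structure of a translation invariant framing.
\end{itemize}
\end{lem}

\begin{proof}
Let $\tilde E\to E$ be the covering associated with $\rho$. Pull back a line bundle of degree $N$ on $E$ to a line bundle $\tilde L$ on $\tilde E$. Then $\tilde L$ is very ample and carries an action of $G$. Decomposing $H^0(\tilde E,\tilde L)$ by characters and applying Riemann--Roch shows that it is a sum of $N$ copies of the regular representation. We obtain an equivariant embedding of $\tilde E$ in a projective space $\PP$ with linear $G$--action. An element $g\neq 1$ has eigenspaces of dimension at most $N|G|/2$, so the locus in $\PP$ where the action is not free has codimension at least four.

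Let $Q=\PP/G$, let $q=\dim Q$, and let $\Sigma\subset Q$ be the image of the non-free locus. Then $Q$ is projective, $Q-\Sigma$ is smooth, and $E\subset Q-\Sigma$. Choose an ample line bundle $M$ on $Q$ such that $\mathcal I_E\otimes M$ is globally generated, where $\mathcal I_E$ is the ideal sheaf of $E$. Let $T$ be the common zero locus of $q-3$ general sections of $\mathcal I_E\otimes M$ (cf \cite{AK}). It misses $\Sigma$, since $\dim\Sigma<q-3$. Away from $E$ the intersection is transverse by Bertini's theorem. Along $E$, the derivatives of the equations are $q-3$ general sections of a globally generated bundle of rank $q-1$. Such sections are dependent only in codimension three, so on the curve $E$ they are independent everywhere. Thus $T$ is a smooth threefold containing $E$.

The preimage $\tilde T\subset\PP$ of $T$ is a transverse complete intersection on which $G$ acts freely. By Lemma \ref{lem:lefschetz} the map $\tilde T\to\PP$ is $3$--connected. This proves (i) and shows that $\pi_2(T)\cong\pi_2(\PP)\cong\Z$. The bundle $\OO(1)$ descends to $T$. There it has degree one on a generator of $\pi_2(T)$ and degree $N$ on $E$. If $G$ is cyclic, then $H_2(G;\Z)=0$, so $\pi_2(T)\to H_2(T;\Z)$ is onto by Hopf's theorem. This proves (ii).

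Since $\omega_E$ is trivial, the normal bundle of $E$ has determinant $\omega_T^{-1}|_E$. Serre duality gives $H^2(T,\omega_T)\cong H^1(T,\OO_T)^*$, which vanishes because $\pi_1(T)$ is finite. The Hartshorne--Serre construction now gives (iii).

The isomorphism in (iii) trivializes the determinant of $W-\tau_T$, and so defines a spin structure. Along $E$, the derivative of the section identifies $W$ with the normal bundle. The induced trivialization of $\omega_E$ is therefore holomorphic, and hence translation invariant. This proves (iv).
\end{proof}

Apply the lemma twice. Let $(E_0,T_0,W_0)$ come from a surjection $\Z^2\to\Z/4$ which sends a basis $(\alpha,\beta)$ to $(1,0)$. Let $(E_1,T_1,W_1)$ come from the reduction $\Z^2\to(\Z/4)^2$. Set
\[
P=T_0\times T_1^{\,d-1},\qquad V=W_0\boxplus W_1\boxplus\cdots\boxplus W_1,\qquad A=E_0\times E_1^{\,d-1}.
\]
Then $P$ has dimension $3d$ and fundamental group $\pi$. The bundle $V$ has rank $2d$, and the abelian variety $A$ is the zero locus of a section of $V$ transverse to zero.

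Choose an embedding $h\colon P\to\PP^m$ and put $H=h^*\OO(1)$. Let $t$ be a positive multiple of $N^{2m}$, so large that $V\otimes H^{t-1}$ is globally generated.

\begin{dfn}\label{dfn:X}
Let $X\subset P$ be the zero locus of a general section of $V\otimes H^t$. For general sections $s_0,s_1$ of $H^t$, let
\[
X'=\{(x,[u_0:u_1])\in X\times\PP^1\ :\ u_0s_0(x)+u_1s_1(x)=0\}.
\]
The \textit{blow-up map} is the projection $X'\to X$.
\end{dfn}

By Bertini's theorem the section defining $X$ is transverse to zero, and $s_0=s_1=0$ defines a smooth subvariety of codimension two in $X$. The variety $X'$ is the blow-up of $X$ along this subvariety. Write
\[
Y=P\times\PP^1,\qquad V'=V\boxplus\OO(1),
\]
and regard $H$ also as a line bundle on $Y$. Then $X'$ is the zero locus in $Y$ of a section of $V'\otimes H^t$ transverse to zero.

\begin{lem}\label{lem:connected}
The inclusions $X\to P$ and $X'\to Y$ are $d$--connected. The variety $X$ has dimension $d$, fundamental group $\pi$, and ample canonical bundle.
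\end{lem}

\begin{proof}
The bundle $V\otimes H^t$ is positive, so Lemma \ref{lem:lefschetz} applies to $X\to P$. It follows that $X\times\PP^1\to Y$ is $d$--connected. The same lemma applies to $X'$, which is a smooth ample divisor in the $(d+1)$--fold $X\times\PP^1$. Finally $\det V\cong\omega_P^{-1}$, so adjunction gives $\omega_X\cong H^{2dt}|_X$.
\end{proof}

\begin{rmk}\label{rmk:outline}
The proof of Theorem A compares $X$ and $X'$ with the zero loci $A$ and $A\times\mathrm{pt}$ that arise for $t=0$. The map $A\to B\pi$ ignores the circle $\beta$, whose invariant framing represents $\eta$. So the spin bordism class of $A$ in $B\pi$ is $\eta$ times that of an $r$--torus. The Twisting Theorem passes this information to $X$, and gives $\cat X\geq r$. Over $Y$, on the other hand, the bundle $\OO(1)$ kills $\eta$. This will make the normal bordism class of $X'$ divisible by $N$, and such a class comes from the universal cover of $Y$. Since $X'\to Y$ is $d$--connected, $X'$ then has almost the category of a simply connected variety.
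\end{rmk}

\section{The Twisting Theorem}\label{sec:twisting}

In this section $Y$ is any closed smooth manifold, $F$ is a complex vector bundle on $Y$, and $H=h^*\OO(1)$ for a map $h\colon Y\to\PP^m$.

\begin{thm}[Twisting Theorem]\label{thm:twisting}
Let $N$ be a positive integer, and let $t$ be a positive multiple of $N^{2m}$.
\begin{itemize}
\item[(i)] If $e(F)$ is divisible by $N$, then so is $e(F\otimes H^t)$.
\item[(ii)] Suppose that $F$ has even complex rank and that $F-\tau_Y$ has a spin structure. Then $F\otimes H^t-\tau_Y$ has a spin structure for which the zero loci of $F$ and of $F\otimes H^t$ are congruent modulo $N$ in $\Omega_*^{\Spin}(Y)$.
\end{itemize}
\end{thm}

\noindent Note that the two Euler classes in (i) lie in different groups. To compare them we vary the twist over $\PP^m$. Let $\psi_q\colon\PP^m\to\PP^m$ raise every homogeneous coordinate to the $q$--th power. Then $\psi_q^*\OO(1)\cong\OO(q)$ and $\psi_q\psi_{q'}=\psi_{qq'}$.

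\begin{lem}\label{lem:power}
Let $\mathcal G$ be a parametrized spectrum over $\PP^m$, and suppose that the homotopy groups of its fibers are annihilated by $q$. Let $x$ be a homotopy class of sections of $\mathcal G$ which vanishes over the point $\PP^0$. If $q^m$ divides $t$, then $\psi_t^*x=0$.
\end{lem}

\begin{proof}
Suppose that $x$ vanishes over $\PP^{i-1}$, where $1\leq i\leq m$. Its restriction to $\PP^i$ then comes from the group of sections over $\PP^i$ relative to $\PP^{i-1}$. This group is naturally isomorphic to $H^{2i}(\PP^i,\PP^{i-1};\pi_{2i}\mathcal G_0)$, where $\mathcal G_0$ is the fiber. The map $\psi_q$ preserves the pair $(\PP^i,\PP^{i-1})$ and has degree $q^i$ on it. Hence $\psi_q^*x$ vanishes over $\PP^i$. Since $\psi_q^*\mathcal G$ has the same fibers as $\mathcal G$, we may repeat the argument. After $m$ steps we have $\psi_{q^m}^*x=0$.
\end{proof}

\begin{proof}[Proof of the Twisting Theorem]
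We first record a consequence of the lemma. Let $R$ be a spectrum, let $\zeta$ be a vector bundle over $Y\times\PP^m$, and let $x\in R^0((Y\times\PP^m)^{-\zeta})$.

\medskip
\noindent\textbf{Claim.} If the restriction of $x$ to $Y\times\PP^0$ is divisible by $N$, then so is the pullback of $x$ along $(\mathrm{id},\psi_th)\colon Y\to Y\times\PP^m$.
\medskip

\noindent A class is divisible by $N$ exactly when its image in $(R\wedge\Sp/N)$--cohomology is zero. That image, for the class $x$, is a class of sections of a parametrized spectrum over $\PP^m$. The fiber at $z\in\PP^m$ is the spectrum of maps $Y^{-\zeta_z}\to R\wedge\Sp/N$, where $\zeta_z$ is the restriction of $\zeta$ to $Y\times z$. The homotopy groups of this fiber are annihilated by $N^2$. By Lemma \ref{lem:power}, the class $(\mathrm{id}\times\psi_t)^*x$ is divisible by $N$. Restricting to the graph of $h$ proves the claim.

For (i), take $R=\Sp$, $\zeta=F\boxtimes\OO(1)$ and $x=e(\zeta)$. The restriction of $x$ to $Y\times\PP^0$ is $e(F)$, and its pullback along $(\mathrm{id},\psi_th)$ is $e(F\otimes H^t)$.

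For (ii), let $2c$ be the complex rank of $F$. The virtual bundle $F\boxtimes\OO(1)-F\boxtimes\OO$ has determinant $\OO(2c)$. The square root $\OO(c)$ gives it a spin structure which is trivial over $Y\times\PP^0$. By the Thom isomorphism, the $\MSpin$--Euler classes of $F\boxtimes\OO(1)$ and of $F\boxtimes\OO$ both lie in
\[
\MSpin^0\big((Y\times\PP^m)^{-F\boxtimes\OO}\big).
\]
Their difference vanishes over $Y\times\PP^0$. By the claim, its pullback along $(\mathrm{id},\psi_th)$ is divisible by $N$. The spin structure just chosen pulls back to one on $F\otimes H^t-F$, and we add to it the given one on $F-\tau_Y$. Under the identification $\MSpin^0(Y^{-F})\cong\Omega_*^{\Spin}(Y)$, the pulled back class is then the difference of the two zero loci.
\end{proof}

\section{Section Data for Ganea Fibrations}\label{sec:sections}

The goal of this section is the following criterion. Here $Y$ is any connected finite complex.

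\begin{prop}\label{prop:section}
Let $d\geq 3$. Suppose that $\pi_1(Y)$ has finite order $g$, and let $\xi$ be an oriented stable vector bundle over $Y$. Let $j\colon Z\to Y$ be a $d$--connected map from a closed $2d$--manifold which represents a class in $\Omega_{2d}(Y;\xi)$. If this class is divisible by $g^{2d+1}$, then $\cat Z\leq d+1$.
\end{prop}

\noindent We need two lemmas. The first plays the role of \cite[Lemma 4.1]{P}; compare \cite{DKR}.

\begin{lem}\label{lem:square}
Let $j\colon Z\to Y$ be a $d$--connected map of connected based spaces, with $d\geq 2$. For $k\geq 2$, the square
\[
\xymatrix{
G_k(Z)\ar[r]\ar[d] & G_k(Y)\ar[d]\\
Z\ar[r]_j & Y
}
\]
is $(d+k-1)$--cartesian.
\end{lem}

\begin{proof}
We must show that $F_k(Z)\to F_k(Y)$ is $(d+k-1)$--connected. Changing one join factor at a time writes this map as a composite of $k+1$ maps between simply connected spaces. The cofiber of each has the form $\Sigma^k(C\wedge D)$, where $C$ is the cofiber of $\Omega j$ and $D$ is a based space. Since $\Omega j$ is $(d-1)$--connected, the reduced homology of $\Sigma^k(C\wedge D)$ vanishes in degrees at most $d+k-1$. The relative Hurewicz theorem completes the proof.
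\end{proof}

\begin{lem}\label{lem:transfer}
Let $p\colon\tilde Y\to Y$ be a covering of degree $g$, and let $\xi$ be an oriented stable bundle over $Y$. For every $y\in\Omega_n(Y;\xi)$, the class $g^{n+1}y$ lies in the image of $\Omega_n(\tilde Y;p^*\xi)$.
\end{lem}

\begin{proof}
Let $\phi$ be the self-map of $Y^\xi$ given by the transfer followed by $p$. It induces multiplication by $g$ on homology with any coefficients. Hence $\phi-g$ acts as zero on the $E^2$--term of the Atiyah--Hirzebruch spectral sequence, and it strictly lowers the skeletal filtration of $\pi_n(Y^\xi)$. That filtration has $n+1$ stages, so $(\phi-g)^{n+1}y=0$. Expanding the left side shows that $g^{n+1}y$ is in the image of $\phi$, and therefore in the image of $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:section}]
Let $\tilde Y$ be the universal cover. By Lemma \ref{lem:transfer} there is a normal bordism $J\colon B\to Y$ from $Z$ to a manifold $Z_0$ whose map to $Y$ factors through $\tilde Y$. The manifold $B$ has dimension $2d+1$. After surgeries below the middle dimension in its interior \cite[Theorem 1.2]{W}, we may assume that $J$ is $d$--connected. Since $j$ is also $d$--connected, the pair $(B,Z)$ is $(d-1)$--connected. Poincar\'e duality then gives
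\begin{equation}\label{eq:duality}
H^i(B,Z_0;\mathcal M)\cong H_{2d+1-i}(B,Z;\mathcal M)=0\qquad\text{for } i\geq d+2
\end{equation}
and for every local coefficient system $\mathcal M$ on $B$.

The fiber $F_{d+1}(\tilde Y)$ is $(2d+2)$--connected, so the map $Z_0\to\tilde Y$ lifts to $G_{d+1}(\tilde Y)$. By naturality, $J|_{Z_0}$ lifts to $G_{d+1}(Y)$. The obstructions to extending this lift over $B$ lie in the groups
\[
H^i\big(B,Z_0;\pi_{i-1}F_{d+1}(Y)\big).
\]
For $i\leq d+1$ the coefficients vanish, since $F_{d+1}(Y)$ is $d$--connected. For $i\geq d+2$ the groups vanish by \eqref{eq:duality}. So $J$ lifts to $G_{d+1}(Y)$.

Restricting the lift to $Z$ gives a section of $Z\times_YG_{d+1}(Y)\to Z$. By Lemma \ref{lem:square}, the map
\[
G_{d+1}(Z)\longrightarrow Z\times_YG_{d+1}(Y)
\]
is $2d$--connected. As $Z$ has dimension $2d$, the section lifts up to homotopy to $G_{d+1}(Z)$. Thus the fibration $G_{d+1}(Z)\to Z$ has a section.
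\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proofs}

We return to the notation of Section \ref{sec:blowup}, and treat the blow-up first.

\begin{lem}\label{lem:blowup}
We have $\cat X'=d+1$. The mod $2$ cup length of $X'$ is also $d+1$.
\end{lem}

\begin{proof}
We show that $e(V')$ is divisible by $N$. It is the external product of the Euler classes of $W_0$, of $d-1$ copies of $W_1$, and of the bundle $\OO(1)$ on $\PP^1$.

Put $\xi_0=W_0-\tau_{T_0}$, so that $e(W_0)$ is the class of $E_0$ in $\Omega_2(T_0;\xi_0)$. By Lemma \ref{lem:threefold}(ii), the homology class of $E_0$ is $N$ times that of a map $S^2\to T_0$. Since $c_1(\xi_0)=0$, the bundle $\xi_0$ is trivial over this sphere, and so the sphere represents a class $y\in\Omega_2(T_0;\xi_0)$. Then $e(W_0)-Ny$ maps to zero in $H_2(T_0;\Z)$.

The kernel of $\Omega_2(T_0;\xi_0)\to H_2(T_0;\Z)$ consists of multiples of $\eta$. Indeed, in the Atiyah--Hirzebruch spectral sequence it is built from quotients of $H_1(T_0;\pi_1\Sp)$ and $H_0(T_0;\pi_2\Sp)$. Every element of the first group is represented by $\eta$ times a loop, and the second group is generated by $\eta^2$. Hence
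\[
e(W_0)=Ny+\eta z\qquad\text{for some } z\in\Omega_1(T_0;\xi_0).
\]
The bundle $\OO(1)-\tau_{\PP^1}$ has $w_2\neq 0$, so its Thom spectrum is $S^0\cup_\eta e^2$. The first homotopy group of this spectrum is zero, and therefore $\eta\cdot e(\OO(1))=0$. It follows that
\[
e(W_0)\times e(\OO(1))=N\big(y\times e(\OO(1))\big),
\]
and that $e(V')$ is divisible by $N$.

By Theorem \ref{thm:twisting}(i), the class of $X'$ in $\Omega_{2d}(Y;V'\otimes H^t-\tau_Y)$ is divisible by $N=|\pi_1(Y)|^{2d+1}$. The inclusion $X'\to Y$ is $d$--connected by Lemma \ref{lem:connected}. Proposition \ref{prop:section} now gives $\cat X'\leq d+1$.

For the lower bound, let $\bar x_1,\dots,\bar x_r\in H^1(Y;\Z/2)$ come from the coordinates of $\pi$. Their product is nonzero on the torus $S^1_\alpha\times E_1^{\,d-1}\subset A$, where $S^1_\alpha\subset E_0$ is the circle in the class $\alpha$. Since $d\leq r$, the class $\bar x_1\cdots\bar x_d$ is nonzero. A $d$--connected map is injective on $H^d$, so this class remains nonzero on $X'$. By Poincar\'e duality it has nonzero product with some element of $H^d(X';\Z/2)$. Thus the mod $2$ cup length of $X'$ is at least $d+1$.
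\end{proof}

To bound $\cat X$ from below, we refine the classes $\bar x_i$ so that their product can detect $\eta$. Let $R$ be the Postnikov truncation of $\Sp/4$ that retains $\pi_0$ and $\pi_1$.

\begin{lem}\label{lem:moore}
\textup{(i)} There is a map $x\colon\Sigma^\infty B\Z/4\to\Sigma R$ whose restriction to the generating circle is a generator of $\pi_0R\cong\Z/4$.\\
\textup{(ii)} The group $\Lambda=\pi_1(\MSpin\wedge R^{\wedge r})$ is annihilated by $8$. If $\iota$ generates $\pi_0(\MSpin\wedge R^{\wedge r})\cong\Z/4$, then $\eta\iota\neq 0$ in $\Lambda$.
\end{lem}

\begin{proof}
(i) The $2$--skeleton of $B\Z/4$ has suspension spectrum $\Sigma\Sp/4$. The $3$--skeleton is a lens space. It is parallelizable, so its top cell splits off stably. Hence the map $\Sigma\Sp/4\to\Sigma R$ extends over the $3$--skeleton. It extends over the remaining cells because $\pi_iR=0$ for $i\geq 2$.

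(ii) Both $\Sp\to\MSpin$ and $\Sp/4\to R$ are $2$--connected maps of connective spectra. So we may replace $\MSpin\wedge R^{\wedge r}$ by $(\Sp/4)^{\wedge r}$. The first integral homology group of this spectrum is annihilated by $4$, and the kernel of the Hurewicz map on $\pi_1$ is generated by $\eta\iota$. Thus $8\Lambda=0$.

If $\eta\iota$ were zero, then $\iota$ would extend to a map $S^0\cup_\eta e^2\to(\Sp/4)^{\wedge r}$, and $Sq^2$ would be nonzero on the bottom cohomology class of the target. But all Steenrod squares of positive degree vanish on $H^*(\Sp/4;\Z/2)$. By the Cartan formula they also vanish for the smash power.
\end{proof}

Pulling $x$ back along the coordinates of $\pi$ gives maps $x_1,\dots,x_r\colon\Sigma^\infty B\pi\to\Sigma R$. Evaluating their product on spin bordism classes defines homomorphisms
\[
\Phi\colon\Omega_n^{\Spin}(B\pi)\longrightarrow\pi_{n-r}(\MSpin\wedge R^{\wedge r}),
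\]
which commute with multiplication by $\eta$. For $n=2d$ the target is $\Lambda$.

\begin{lem}\label{lem:X}
The variety $X$ has a spin structure with $\Phi[X]\neq 0$. In particular, $\cat X\geq 2d-1$.
\end{lem}

\begin{proof}
Give $V-\tau_P$ the spin structure provided by Lemma \ref{lem:threefold}. By part (iv) of that lemma, the induced spin structure on $A$ comes from an invariant framing. As a spin manifold, $A$ is therefore the product of the circle $S^1_\beta$, which represents $\eta$, with the $r$--torus $A_0=S^1_\alpha\times E_1^{\,d-1}$. Since $\beta$ maps to zero in $\pi$, the map $A\to B\pi$ factors up to homotopy through the projection to $A_0$. Hence
\[
[A]=\eta\,[A_0]\qquad\text{in }\Omega_{2d}^{\Spin}(B\pi).
\]
The map $A_0\to B\pi$ is the product of the $r$ generating circles. The class $\Phi[A_0]$ lies in a bottom homotopy group, so it can be computed in homology, and it is a generator $\iota$. Thus $\Phi[A]=\eta\iota$, which is nonzero by Lemma \ref{lem:moore}(ii).

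The rank of $V$ is even. By Theorem \ref{thm:twisting}(ii), $X$ has a spin structure for which $[X]-[A]$ is divisible by $N$ in $\Omega_{2d}^{\Spin}(P)$, and hence in $\Omega_{2d}^{\Spin}(B\pi)$. As $8$ divides $N$, we conclude that $\Phi[X]=\Phi[A]\neq 0$. So the product $x_1\cdots x_r$ is essential on $X$, and the cup length bound gives $\cat X\geq r$.
\end{proof}

The remaining ingredient is well known, and we include its proof.

\begin{lem}\label{lem:top}
Let $f\colon M'\to M$ be a degree one map of closed connected oriented $n$--manifolds, $n\geq 3$. If $\cat M=n$, then $\cat M'=n$.
\end{lem}

\begin{proof}
The fiber $F_{n-1}(M)$ is $(n-2)$--connected. So the only obstruction to a section of $G_{n-1}(M)\to M$ is the primary one, which lies in $H^n(M;\pi_{n-1}F_{n-1}(M))$. It is nonzero by hypothesis. By Poincar\'e duality, $f^*$ is injective on cohomology with any local coefficients. Hence $f$ does not lift to $G_{n-1}(M)$, and $\cat M'\geq n$. Category never exceeds dimension.
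\end{proof}

\begin{proof}[Proof of Theorem A]
Take the blow-up map of Definition \ref{dfn:X}. Lemma \ref{lem:connected} gives the statements about $\omega_X$ and $\pi_1(X)$. By Lemma \ref{lem:blowup} we have $\cat X'=d+1<2d$, so $\cat X<2d$ by Lemma \ref{lem:top}. Lemma \ref{lem:X} then gives $\cat X=2d-1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
(i) A birational morphism has degree one. Rudyak's theorem for manifolds of dimension at most four \cite{R2} shows that $d\geq 3$. The $d$--th power of an ample class on $X'$ is nonzero, so $\cat X'\geq d$. Lemma \ref{lem:top} shows that $\cat X<2d$.

(ii) Set
\[
d_0=b-a+2,\qquad i=2d-1-b,\qquad k=a-d-1.
\]
Then $d_0\geq 3$, the integers $i$ and $k$ are nonnegative, and $d_0+i+k=d$. Let $X_0'\to X_0$ be the blow-up map of Definition \ref{dfn:X} in dimension $d_0$. Let $S$ be the product of $(\PP^1)^i$ with an abelian variety of dimension $k$. Then $X_0'\times S\to X_0\times S$ is the blow-up of a smooth projective $d$--fold along a smooth center.

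As a manifold, $S$ is a product of $i+2k$ spheres. The product inequality and Theorem A give
\[
\cat(X_0'\times S)\leq d_0+1+i+2k=a,\qquad \cat(X_0\times S)\leq 2d_0-1+i+2k=b.
\]
The first bound is attained by the mod $2$ cup length, by Lemma \ref{lem:blowup} and the K\"unneth theorem. For the second, consider the $2d_0-1$ classes $x_j$ on $X_0$ together with the $i+2k$ stable cohomotopy classes given by projecting $S$ onto its sphere factors. Choose any spin structure on $S$. The product of these $b$ classes, evaluated on the spin bordism class of $X_0\times S$, equals $\pm\Phi[X_0]$. This is nonzero by Lemma \ref{lem:X}, and so $\cat(X_0\times S)=b$.
\end{proof}

\begin{thebibliography}{CLOT}

\bibitem[AK]{AK} A. Altman and S. Kleiman, \textit{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), 775--790.

\bibitem[Ar]{Ar} E. Arrondo, \textit{A home-made Hartshorne--Serre correspondence}, Rev. Mat. Complut. \textbf{20} (2007), 423--443.

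\bibitem[AR]{AR} M. F. Atiyah and E. Rees, \textit{Vector bundles on projective $3$--space}, Invent. Math. \textbf{35} (1976), 131--153.

\bibitem[Bo]{Bo} D. Bolotov, \textit{Gromov's macroscopic dimension conjecture}, Algebr. Geom. Topol. \textbf{6} (2006), 1669--1676.

\bibitem[BD]{BD} D. Bolotov and A. Dranishnikov, \textit{On Gromov's conjecture for totally non-spin manifolds}, J. Topol. Anal. \textbf{8} (2016), 571--587.

\bibitem[CLOT]{CLOT} O. Cornea, G. Lupton, J. Oprea and D. Tanr\'e, \textit{Lusternik--Schnirelmann category}, Math. Surveys Monogr. \textbf{103}, Amer. Math. Soc., 2003.

\bibitem[Dr]{Dr} A. Dranishnikov, \textit{The LS category of the product of lens spaces}, Algebr. Geom. Topol. \textbf{15} (2015), 2983--3008.

\bibitem[DKR]{DKR} A. Dranishnikov, M. Katz and Yu. Rudyak, \textit{Small values of the Lusternik--Schnirelmann category for manifolds}, Geom. Topol. \textbf{12} (2008), 1711--1727.

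\bibitem[DK]{DK} A. Dranishnikov and D. Kundu, \textit{Rudyak's conjecture for lower dimensional $1$--connected manifolds}, arXiv:2508.18534.

\bibitem[DSa]{DSa} A. Dranishnikov and R. Sadykov, \textit{The Lusternik--Schnirelmann category of a connected sum}, Fund. Math. \textbf{251} (2020).

\bibitem[DSc]{DSc} A. Dranishnikov and J. Scott, \textit{Surgery approach to Rudyak's conjecture}, arXiv:2008.06002.

\bibitem[Gr]{Gr} P. Griffiths, \textit{Hermitian differential geometry, Chern classes, and positive vector bundles}, in: Global Analysis, Univ. Tokyo Press, 1969, 185--251.

\bibitem[Ko]{Ko} U. Koschorke, \textit{Vector fields and other vector bundle morphisms: a singularity approach}, Lecture Notes in Math. \textbf{847}, Springer, 1981.

\bibitem[Kr]{Kr} M. Kreck, \textit{Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem[P]{P} J. W. Peter, \textit{On the stabilization of embedded thickenings}, arXiv preprint, 2012.

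\bibitem[R1]{R1} Yu. Rudyak, \textit{On category weight and its applications}, Topology \textbf{38} (1999), 37--55.

\bibitem[R2]{R2} Yu. Rudyak, \textit{Maps of degree $1$ and Lusternik--Schnirelmann category}, Topology Appl. \textbf{221} (2017), 225--230.

\bibitem[Se]{Se} J.-P. Serre, \textit{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: Symposium Internacional de Topolog\'ia Algebraica, Mexico City, 1958, 24--53.

\bibitem[W]{W} C. T. C. Wall, \textit{Surgery on compact manifolds}, second edition, Math. Surveys Monogr. \textbf{69}, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
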